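\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\M{\mathcal M}
\def\F{\mathcal F}
\def\Q{\mathcal Q}
\def\DS{\mathcal{DS}}
\def\cyl{\mathbf C}
\def\eps{\varepsilon}
\def\phi{\varphi}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title{Multifractal analysis for surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the dimension spectrum of equilibrium states for an arbitrary $C^\infty$ surface diffeomorphism with positive entropy. The potential is H\"older with supremum below its pressure, so measures of maximal entropy are included. Nothing is assumed about hyperbolicity or tangencies. We prove that the pressure determines the $L^q$ spectrum from $q=1/2$ up to the point $q_c>1$ at which measures of zero entropy take over, and that the dimension spectrum is its Legendre transform on the corresponding range. For the SRB measures of Benedicks--Carleson H\'enon attractors we prove the same formalism near $q=1$, show that the spectrum is non-trivial, and show that the pressure formula fails once $q$ is slightly larger than $2$.
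\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a Borel probability measure on a compact metric space. We write $\underline d_\mu(x)$ and $\overline d_\mu(x)$ for the lower and upper limits of $\log\mu(B(x,r))/\log r$ as $r\to0$. When they agree, their value $d_\mu(x)$ is the \emph{pointwise dimension} at $x$. The \emph{dimension spectrum} of $\mu$ is
$$\DS_\mu(\alpha):=\dim_H\{x:d_\mu(x)=\alpha\}.$$
For $q\ge0$, let $Z_q(r)$ be the supremum of $\sum_i\mu(B_i)^q$ over families of disjoint balls of radius $r$ centred in the support of $\mu$. Let $\underline\tau(q)$ and $\overline\tau(q)$ be the lower and upper limits of $\log Z_q(r)/\log(1/r)$. Their common value $\tau(q)$, if there is one, is the \emph{$L^q$ spectrum}.

The multifractal formalism \cite{H} predicts that, for natural invariant measures, $\tau$ can be computed from the pressure and $\DS_\mu$ is its Legendre transform. Strange attractors were among its motivations, and the H\'enon attractor has long been a test case \cite{GBP,OGY}. For Gibbs measures on uniformly hyperbolic sets of surface diffeomorphisms, it was proved by Simpelaere \cite{Si} and by Pesin and Weiss \cite{PW}.

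Outside uniform hyperbolicity, most results are one-dimensional. Todd \cite{To} treated multimodal maps with growth along the critical orbits, and H\"older potentials with $\sup\phi-\inf\phi<h_{top}(f)$. He obtained the formalism for $q$ near $1$, and under stronger growth for $q$ near $0$. Iommi and Todd \cite{IT} enlarged both the range and the class of potentials. In dimension two, Young's formula \cite{Y82} for the dimension of a hyperbolic measure supplies one point of the spectrum. Barreira and Iommi \cite{BI} studied parabolic horseshoes, and Takahasi \cite{Ta} found the Lyapunov spectrum of H\'enon-like maps at their first bifurcation. The equilibrium states themselves are now well understood, through the work of Berger \cite{Be}, Sarig \cite{Sa13}, and Buzzi, Crovisier and Sarig \cite{BCS1,BCS2,BCS3}. To our knowledge, however, the dimension spectrum had not been found on any interval, either for H\'enon attractors or for general surface diffeomorphisms.

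The one-dimensional method does not carry over. There, an inducing scheme lives on an interval on which the original and the induced measures are comparable, so the problem moves to a countable shift. On a surface the base of the scheme is a Cantor set. Other floors of the tower come arbitrarily close to it after being folded at tangencies, and a small ball can collect mass from all of them. The purpose of this paper is to control this effect with no information about the tangencies.

\subsection{Key definitions and main results}

Let $f$ be a $C^\infty$ diffeomorphism of a closed surface $M$. A \emph{homoclinic class} is the closure of the set of saddles homoclinically related to a given saddle. Fix a class $\Lambda$ with positive topological entropy. For an ergodic measure $\nu$, let $\lambda^u(\nu)$ and $\lambda^s(\nu)$ be the largest Lyapunov exponents of $f$ and of $f^{-1}$. Let $\M_+$ be the set of ergodic probability measures on $\Lambda$ with entropy $h(\nu)>0$. By Ruelle's inequality, both exponents are at least $h(\nu)$ on $\M_+$.

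We consider H\"older potentials $\phi:M\to\R$, normalised to have zero pressure on $\Lambda$, with
\begin{equation}\label{eq:pot}
\sup_\Lambda\phi<P(\phi|_\Lambda)=0.
\end{equation}
Such a potential has a unique equilibrium state $\mu_\phi$ on $\Lambda$, see \cite{N,BCS1}. By \cite[Theorem 1]{BCS1}, every ergodic equilibrium state on $M$ of a H\"older potential with $\sup\phi-\inf\phi<h_{top}(f)$ arises in this way. In particular, so does every ergodic measure of maximal entropy when $h_{top}(f)>0$.

For $*\in\{u,s\}$ and $q,\alpha\in\R$, put
\begin{equation}\label{eq:T}
T^*_\phi(q):=\sup_{\nu\in\M_+}\frac{h(\nu)+q\int\phi\,d\nu}{\lambda^*(\nu)},\qquad
T_\phi:=T_\phi^u+T_\phi^s,
\end{equation}
and $L_\phi(\alpha):=\inf_{q\in\R}(T_\phi(q)+q\alpha)$. The functions $T_\phi^*$ are convex, finite for $q\ge0$, and vanish at $1$. Write $\alpha^*(\nu):=-\int\phi\,d\nu/\lambda^*(\nu)$ and
$$\alpha_{\min}:=\inf_{\M_+}\alpha^u+\inf_{\M_+}\alpha^s,\qquad
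\alpha_{\max}:=\sup_{\M_+}\alpha^u+\sup_{\M_+}\alpha^s.$$

For large $q$, a measure of zero entropy may give a larger value than the supremum in \eqref{eq:T}, as happens for Chebyshev polynomials \cite{MS}. Let $a^*$ be the infimum of $\alpha^*(\nu)$ over ergodic $\nu$ on $\Lambda$ with $h(\nu)=0<\lambda^*(\nu)$, and set
$$q_c:=\sup\{q\ge1: T_\phi^*(q)\ge-qa^*\text{ for }*=u,s\}.$$
Since $a^*>0$, we always have $q_c>1$. Since $T_\phi^*(q)/q$ is non-increasing, the two inequalities hold throughout $[1,q_c)$. If $a^*\ge\inf_{\M_+}\alpha^*$ for $*=u,s$, then $q_c=\infty$.

\begin{maintheorem}\label{thm:A}
Let $f$ be a $C^\infty$ diffeomorphism of a closed surface, $\Lambda$ a homoclinic class with positive entropy, and $\phi$ a H\"older potential satisfying \eqref{eq:pot}. For $\mu=\mu_\phi$ the following hold.
\begin{itemize}
\item[(a)] For $\frac12\le q<q_c$, the limit $\tau(q)$ exists and equals $T_\phi(q)$.
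\item[(b)] For every $\alpha\in(\alpha_{\min},\alpha_{\max})$ we have $\DS_\mu(\alpha)\ge L_\phi(\alpha)$. There is equality whenever the infimum defining $L_\phi(\alpha)$ is attained in $[\frac12,q_c)$.
\item[(c)] The function $\tau$ is real analytic near $1$. Unless $\alpha_{\min}=\alpha_{\max}$, the spectrum $\DS_\mu$ is real analytic and strictly concave near $\dim_H\mu$.
\end{itemize}
\end{maintheorem}

For a measure of maximal entropy, the exception in (c) means that all measures in $\M_+$ have the same Lyapunov exponents.

Next consider the H\'enon maps $f(x,y)=(1-ax^2+y,bx)$. For small $b>0$, let $\Omega_b$ be the positive measure set of parameters $a$, close to $2$, to which the theory of Benedicks, Carleson and Young \cite{BC,BY1,BY2} applies. The attractor $\Lambda$ is the closure of the unstable manifold of a fixed point $z_*$, and is the support of a unique SRB measure. It is a homoclinic class by \cite[Section 1.3]{BCS1}. Here and below we modify $f$ outside a large disc to obtain a diffeomorphism of the sphere. With $\phi=-\log\|Df|_{E^u}\|$, formula \eqref{eq:T} becomes
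$$T_\phi(q)=1-q+\sup_{\nu\in\M_+}\frac{h(\nu)-q\lambda^u(\nu)}{\lambda^u(\nu)+|\log b|}.$$

\begin{maintheorem}\label{thm:B}
Let $\mu$ be the SRB measure of a H\'enon map with $b>0$ small and $a\in\Omega_b$.
\begin{itemize}
\item[(a)] Near $q=1$, the function $\tau$ exists, is real analytic and equals $T_\phi$.
\item[(b)] For each $b$, with at most one exceptional $a$, we have $\DS_\mu=L_\phi$ on a neighbourhood of $\dim_H\mu$. There this function is real analytic and strictly concave.
\item[(c)] Given $\eta>0$, if $b$ is small enough then $\underline\tau(q)>T_\phi(q)$ for all $q\ge2+\eta$.
\end{itemize}
\end{maintheorem}

Part (c) confirms the breakdown of the hyperbolic formula predicted in \cite{GBP,OGY}. The local assertions of both theorems come from the next result, whose terms are defined in Section~\ref{sec:schemes}.

\begin{maintheorem}\label{thm:C}
Let $f$ be a $C^2$ diffeomorphism of a closed surface, and let $\mu$ have an inducing scheme with exponential tails. Then $\tau$ exists and is real analytic on a neighbourhood of $1$, and $-\tau'(1)=\dim_H\mu$. For $q$ in this neighbourhood,
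$$\DS_\mu(-\tau'(q))=\tau(q)-q\tau'(q).$$
\end{maintheorem}

\begin{remark}
These results do not describe the whole spectrum. Outside the range in Theorem~\ref{thm:A}(b) we prove only the lower bound, and we do not know whether $\frac12$ can be replaced by a smaller number. Theorem~\ref{thm:B}(c) shows that exponential tails alone do not give a pressure formula for all $q$.
\end{remark}

\section{The measures and their inducing schemes}\label{sec:schemes}

We write $S_n\phi=\phi+\dots+\phi\circ f^{n-1}$. The Bowen ball $B_n(x,\eps)$ consists of the points whose orbits stay within $\eps$ of that of $x$ at times $0,\dots,n-1$. The letter $C$ denotes constants which may change from line to line.

\subsection{Inducing schemes}

Let $S$ be a countable alphabet, $\sigma$ the shift on $\Sigma=S^\Z$, and $R:S\to\N$ a function. We put $R(\omega)=R(\omega_0)$. The \emph{duration} of a word is the sum of $R$ over its letters. For $G:\Sigma\to\R$ and $i\in\Z$, define $G_i$ by $G_0=0$ and $G_{i+1}-G_i=G\circ\sigma^i$. We call $G$ \emph{locally H\"older} if, for some $\vartheta<1$, we have $|G(\omega)-G(\omega')|\le C\vartheta^k$ whenever $\omega_i=\omega_i'$ for $0\le i\le k$.

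An \emph{inducing scheme} for an invariant measure $\mu$ consists of $S$, $R$, a map $\pi:\Sigma\to M$ with $\pi\circ\sigma=f^R\circ\pi$, and locally H\"older functions $U,V,\Phi$. We require the following, for some $K,\chi>0$ and $\vartheta<1$.
\begin{itemize}
\item[(S1)] If $i_0\le0\le i_1$ and $\omega_i=\omega_i'$ for $i_0\le i<i_1$, then
$$d(f^n\pi\omega,f^n\pi\omega')\le K\vartheta^{\min(n-R_{i_0},\,R_{i_1}-n)}\quad\text{for }R_{i_0}\le n\le R_{i_1}.$$
\item[(S2)] There is a $Df^R$-invariant splitting $T_{\pi\omega}M=E^u\oplus E^s$ into lines making an angle of at least $1/K$. For $k\ge0$ we have $U_k,V_k\ge\chi R_k-K$ and
$$\big|\log\|Df^{R_k}|_{E^u}\|-U_k\big|\le K,\qquad \big|\log\|Df^{R_k}|_{E^s}\|+V_k\big|\le K.$$
\item[(S3)] For every finite $S'\subset S$, the map $\pi$ is finite-to-one on $(S')^\Z$.
\item[(S4)] We have $|\Phi|\le KR$. There is a $\sigma$-invariant probability $\bar\mu$ with $\int R\,d\bar\mu<\infty$, such that $K^{-1}\le\bar\mu[\omega_0\dots\omega_{k-1}]e^{-\Phi_k(\omega)}\le K$ and
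$$\mu=\frac1{\int R\,d\bar\mu}\sum_{j\ge0}f^j_*\pi_*\big(\bar\mu|_{\{R>j\}}\big).$$
\end{itemize}
The scheme has \emph{exponential tails} if $\int e^{2\beta R}d\bar\mu<\infty$ for some $\beta>0$. Note that $|U|,|V|\le CR$, and that $\pi(\Sigma)$ lies in the support of $\mu$. The measure $\mu$ is the image under $(\omega,j)\mapsto f^j\pi\omega$ of the natural invariant probability $\hat\mu$ on the tower $\{(\omega,j):0\le j<R(\omega)\}$.

\begin{remark}\label{rmk:concat}
Let $W$ be a finite set of words of the same duration $N$. Concatenating and applying $\pi$ gives a continuous finite-to-one semiconjugacy $\Pi$ from the full shift $W^\Z$ to $f^N$. Hence the image of the uniform Bernoulli measure has entropy $\log\#W$ for $f^N$.
\end{remark}

Let $S'\subset S$ be finite, with at least two letters. Define $T^u_{S'}(q)$ and $T^s_{S'}(q)$ as the values of $t$ for which $q\Phi-tU$ and $q\Phi-tV$, respectively, have zero pressure on $(S')^\Z$. Put $T_{S'}=T^u_{S'}+T^s_{S'}$. These functions are analytic in $q$ and increase with $S'$. The schemes constructed below satisfy
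\begin{equation}\label{eq:induced}
\Phi_k=S_{R_k}\phi\circ\pi+O(1).
\end{equation}
In that case (S3) and Abramov's formula give $T^*_{S'}\le T^*_\phi$.

\subsection{Existence of inducing schemes}

By a \emph{coding} of $\Lambda$ we mean an irreducible countable Markov shift $X$ with a H\"older semiconjugacy $X\to\Lambda$ having two properties.
\begin{itemize}
\item It is finite-to-one on the sequences in which some state recurs in the past and some state recurs in the future.
\item Over $X$ there is an invariant H\"older splitting $E^u\oplus E^s$. For some $\chi>0$ and at every point, $\|Df^n|_{E^s}\|$ and $\|Df^{-n}|_{E^u}\|$ have upper exponential growth rate less than $-\chi$.
\end{itemize}

A \emph{$(\chi,\eps)$-Pesin block} is a set of points $y$ with splittings along their orbits such that, for a uniform $K$ and all $n\in\Z$, $k\ge0$,
$$\|Df^k|_{E^s(f^ny)}\|,\ \|Df^{-k}|_{E^u(f^ny)}\|\le Ke^{-\chi k+\eps|n|}.$$
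Following \cite{BCS3}, $\phi$ is \emph{strongly positively recurrent} if there is $\chi>0$ with the following property. For each $\eps>0$ there are $\kappa>0$ and a Borel $(\chi,\eps)$-Pesin block whose $\nu$-measure exceeds $\kappa$, for every ergodic $\nu$ which is homoclinically related to $\mu_\phi$ and has $h(\nu)+\int\phi\,d\nu>-\kappa$.

\begin{theorem}[Sarig; Buzzi, Crovisier and Sarig]\label{thm:BCS}
Let $f$, $\Lambda$ and $\phi$ be as in Theorem~\ref{thm:A}.
\begin{itemize}
\item[(a)] Any finitely many measures in $\M_+$ lift to a common coding \cite{Sa13,BCS1}.
\item[(b)] If ergodic measures $\nu_n$ converge to $\nu\in\M_+$ and $h(\nu_n)\to h(\nu)$, then their exponents converge to those of $\nu$ \cite{BCS2}.
\item[(c)] If $\phi$ is strongly positively recurrent, then $\mu_\phi$ lifts to a coding in which the return time to a state has an exponential tail \cite{BCS3}.
\end{itemize}
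\end{theorem}

For constant potentials the next lemma is in \cite{BCS3}. We follow their route through part (b).

\begin{lemma}\label{lem:SPR}
A H\"older potential satisfying \eqref{eq:pot} is strongly positively recurrent.
\end{lemma}

\begin{proof}
Let $\nu_n$ be ergodic measures on $\Lambda$ with $h(\nu_n)+\int\phi\,d\nu_n\to0$. Entropy is upper semicontinuous \cite{N} and the equilibrium state is unique. So $\nu_n\to\mu_\phi$ and $h(\nu_n)\to h(\mu_\phi)$, and the exponents converge. An invariant lift of $\mu_\phi$ to the projective tangent bundle is a convex combination of the lifts carried by $E^u$ and $E^s$, and is determined by its exponent. Hence the lifts of $\nu_n$ by $E^u$ and by $E^s$ converge to those of $\mu_\phi$.

Fix $\chi>0$ with $2\chi<\lambda^*(\mu_\phi)$ for $*=u,s$. Call a point bad unless both $\|Df^N|_{E^s}\|$ and $\|Df^{-N}|_{E^u}\|$ are less than $e^{-2\chi N}$. Given $\eta>0$, we can choose $N$, independently of the sequence, so that the bad set has $\nu_n$-measure less than $\eta$ for large $n$. Let $Y$ be the set of Oseledets regular points of saddle type which, for every $m\ge0$, have at most $4\eta(2m+1)$ bad iterates in $[-m,m]$. The maximal inequality gives $\nu_n(Y)\ge1/2$. Averaging over blocks of length $N$, we see that for $y\in Y$ the logarithms of $\|Df^k|_{E^s(f^my)}\|$ and $\|Df^{-k}|_{E^u(f^my)}\|$ are at most
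$$-2\chi k+C\eta(|m|+k)+CN.$$
Thus $Y$ is a $(\chi,\eps)$-Pesin block when $\eta$ is small.
\end{proof}

\begin{proposition}\label{prop:schemes}
Let $\mu$ and $\phi$ be as in Theorem~\ref{thm:A} or Theorem~\ref{thm:B}.
\begin{itemize}
\item[(a)] For each finite $\F\subset\M_+$ there is a scheme for $\mu$, satisfying \eqref{eq:induced}, with
$$\sup_{S'}T^*_{S'}(q)\ge\frac{h(\nu)+q\int\phi\,d\nu}{\lambda^*(\nu)}\qquad(\nu\in\F,\ q\in\R,\ *=u,s).$$
\item[(b)] There is a scheme for $\mu$ which satisfies \eqref{eq:induced} and has exponential tails. In the setting of Theorem~\ref{thm:A} it can be chosen so that, on $\pi(\Sigma)$,
\begin{equation}\label{eq:unif}
\|Df^n|_{E^s}\|,\ \|Df^{-n}|_{E^u}\|\le Ke^{-\chi n}\quad\text{for all }n\ge0.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Take a coding to which $\mu$ and the measures in $\F$ lift. The coding preserves entropy, so the lift of $\mu$ is an equilibrium state for a H\"older potential of zero pressure. In the SRB case this uses Pesin's formula and Ruelle's inequality. By \cite{BS}, the lift has full support and induces a Gibbs measure on the full shift of first return loops to any state.

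By Baire's theorem, there is a cylinder on which \eqref{eq:unif} holds and the angle is bounded below. Recode so that this cylinder is a state, and let $S$ be its set of first return loops. Consider the sums along loops of $\log\|Df|_{E^u}\|$, $-\log\|Df|_{E^s}\|$ and $\phi$. By Sinai's lemma they differ by bounded coboundaries from locally H\"older functions $U$, $V$ and $\Phi$. This gives (S1)--(S4).

If $h(\nu)+q\int\phi\,d\nu-t\lambda^u(\nu)>0$, then $q\phi-t\log\|Df|_{E^u}\|$ has positive pressure on $X$. Pressure is approximated by finite subsystems \cite{Sa99}, so $T^u_{S'}(q)>t$ for some $S'$. The stable case is the same, and (a) follows.

For Theorem~\ref{thm:A}, part (b) follows from the same construction, Lemma~\ref{lem:SPR} and Theorem~\ref{thm:BCS}(c). Exponential tails pass from a state to a cylinder by the Gibbs property.

For Theorem~\ref{thm:B} we use the horseshoe with variable return times of \cite{BY2}. It has exponential tails and satisfies Young's conditions (P1)--(P5) of \cite{Y98}. Let $S$ index its branches, and let $\pi\omega$ be the point with past and future itinerary $\omega$. Forward contraction on stable leaves and backward contraction on unstable leaves give (S1). The distortion conditions give $U$, and give (S4) with $\Phi=-U$. On an unstable leaf, a cylinder of length $k$ has measure comparable to $e^{-U_k}$ and diameter $O(\vartheta^{R_k})$, so $U_k\ge\chi R_k-K$. Since the Jacobian is constant, we may take $V=U+R|\log b|$. Finally, $\pi\omega$ determines $(\omega_i)_{i\ge0}$. So $\pi\omega$, together with one past return time, determines all later letters. If $R\le D$ on $S'$, every $D$ consecutive times include a return time. Hence $\pi$ is at most $D$-to-one on $(S')^\Z$.
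\end{proof}

\subsection{Method of proof}

Section~\ref{sec:geom} compares balls with two-sided cylinders. The errors are exponential in the longest return time in the cylinder. In $Z_q(r)$ they are raised to the power $|q-1|$, so exponential tails absorb them near $q=1$. This gives Theorem~\ref{thm:C} in Section~\ref{sec:local}. As in \cite{Si,PW}, the lower bounds use a product of two different Gibbs measures, one for the past and one for the future.

Away from $q=1$ we replace cylinders by Bowen balls, and this is where $C^\infty$ smoothness is needed. Section~\ref{sec:large} bounds the mass of Bowen balls and treats $q>1$. For $q<1$ we must also bound the number of metric balls that cover a Bowen ball. Section~\ref{sec:small} does this with the quantitative Sard theorem, after prolonging the orbit to times at which it is hyperbolic. The prolongations are shown to carry at most half of the entropy allowed by the pressure, which explains the threshold $\frac12$. H\'enon maps are treated in Section~\ref{sec:henon}.

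\section{The pressure for parameters near $1$}\label{sec:param}

We recall some facts about locally H\"older potentials $G$ on a countable full shift, from \cite{MU,Sa99}; see also \cite{HMU}. The pressure is the supremum of the pressures on finite subalphabets. It is finite exactly when $\sum_{a\in S}\sup_{[a]}e^G<\infty$, and then there is a unique invariant Gibbs measure, which is ergodic. In an affine family, the pressure is analytic on the interior of the set where it is finite. Its first derivative in a direction $H$ is the mean of $H$. Its second derivative is the asymptotic variance of $H$, which vanishes only if $H$ minus its mean has bounded Birkhoff sums.

Consider a scheme with exponential tails. Then
$$q\Phi-tU\le\Phi+C(|q-1|+|t|)R,$$
and likewise for $V$. By the implicit function theorem, the equations
$$P(q\Phi-T^u(q)U)=0,\qquad P(q\Phi-T^s(q)V)=0$$
define analytic convex functions near $q=1$, vanishing at $1$. Moreover $T^*=\sup_{S'}T^*_{S'}$. Put $T=T^u+T^s$, and let $m_q^u,m_q^s$ be the two Gibbs measures. For $q$ near $1$ we have $\int e^{\beta R}dm_q^*<\infty$, and
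\begin{equation}\label{eq:alpha}
\alpha(q):=-T'(q)=-\frac{\int\Phi\,dm_q^u}{\int U\,dm_q^u}-\frac{\int\Phi\,dm_q^s}{\int V\,dm_q^s}.
\end{equation}
If $T''(1)=0$, then both variances vanish, and $T$ is affine.

Let $m_q$ be the probability on $\Sigma$ under which $(\omega_i)_{i<0}$ and $(\omega_i)_{i\ge0}$ are independent, with laws given by $m_q^s$ and $m_q^u$ respectively. The same definitions apply for every $q\in\R$ to a finite subalphabet $S'$ of an arbitrary scheme, with $T_{S'}$ in place of $T$.

\section{Cylinders are comparable to balls}\label{sec:geom}

In this section $f$ is $C^2$ and the scheme is arbitrary. From now on, $r$ is small and $\rho:=\log(1/r)$.

For a word $w$ of length $k$, let $U(w)$ and $V(w)$ be the suprema of $U_k$ and $V_k$ on $[w]$. Given $\omega$, let $k,l\ge1$ be minimal with
$$U(\omega_0\dots\omega_{k-1})\ge\rho,\qquad V(\omega_{-l}\dots\omega_{-1})\ge\rho.$$
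Let $\cyl_r(\omega)$ be the cylinder which fixes the coordinates $-l\le i<k$. These \emph{$r$-cylinders} partition $\Sigma$. Let $D(\cyl)$ be the largest value of $R$ on the letters of $\cyl$. If $D\ge D(\cyl_r(\omega))$, then (S2) gives
\begin{equation}\label{eq:stop}
\rho-C\le U_k,\,-V_{-l}\le\rho+CD,\qquad k,l\le C\rho,\qquad R_k-R_{-l}\le C(\rho+D).
\end{equation}

\begin{lemma}\label{lem:geom}
There is $c>0$ such that the following hold for all $\omega\in\Sigma$ and $x=\pi\omega$.
\begin{itemize}
\item[(a)] If $D\ge D(\cyl_r(\omega))$, then $\pi(\cyl_r(\omega))$ has diameter at most $e^{cD}r$.
\item[(b)] If $D\ge D(\cyl_r(\omega))$, $0<\eta\le1$ and $d(x,y)\le\eta e^{-cD}r$, then $d(f^nx,f^ny)\le\eta$ for $R_{-l}\le n\le R_k$.
\item[(c)] If $R(\omega_i)\le D$ for all $i$, and $d(f^nx,f^ny)\le e^{-cD}$ for all $n\in\Z$, then $y=x$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $x_i=f^{R_i}x$, $\xi_i=\exp_{x_i}^{-1}(f^{R_i}y)$ and $A_{i,j}=Df^{R_j-R_i}(x_i)$. By Taylor's formula there is $c_0$ such that, if $R(\omega_i)\le D$ and $|\xi_i|\le e^{-c_0D}$, then
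$$\xi_{i+1}=A_{i,i+1}(\xi_i+\zeta_i)\quad\text{with}\quad|\zeta_i|\le e^{c_0D}|\xi_i|^2.$$
On an interval $[i_0,i_1]$ where this holds, the unstable and stable components satisfy
\begin{equation}\label{eq:duhamel}
\xi_j^u=A_{i_1,j}\xi^u_{i_1}-\sum_{j\le i<i_1}A_{i,j}\zeta_i^u,\qquad
\xi_j^s=A_{i_0,j}\xi^s_{i_0}+\sum_{i_0\le i<j}A_{i,j}\zeta_i^s.
\end{equation}
Up to bounded factors, $A_{i,j}$ has norm $e^{U_j-U_i}$ on $E^u$ and $e^{V_i-V_j}$ on $E^s$.

For (c), let $i_0\to-\infty$ and $i_1\to\infty$. Then $z=\sup|\xi_i|$ satisfies $z\le Ce^{c_0D}z^2$, so $z=0$ if $c$ is large.

For (a), let $y\in\pi(\cyl_r(\omega))$ and let $c_1$ be large. Let $[i_0,i_1]$ consist of the indices $i\in[-l,k]$ for which $R_i$ is at distance at least $c_1D$ from both $R_{-l}$ and $R_k$. If $0$ is not such an index, then $\rho\le CD$ and (a) is trivial. Otherwise (S1) gives $\sum_{i_0\le i\le i_1}|\xi_i|\le C\vartheta^{c_1D}$. Put
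$$w_j=e^{U_j-U_{i_1}}+e^{V_{i_0}-V_j}.$$
We have $e^{U_j-U_i}w_i\le Cw_j$ for $i\ge j$, and $e^{V_i-V_j}w_i\le Cw_j$ for $i\le j$. So by \eqref{eq:duhamel}, $z=\max|\xi_j|/w_j$ satisfies $z\le C+Ce^{c_0D}\vartheta^{c_1D}z$. For large $c_1$ this gives $|\xi_0|\le Cw_0$. Since $R_k-R_{i_1}$ and $R_{i_0}-R_{-l}$ are at most $(c_1+1)D$, we get $w_0\le e^{CD}r$ from \eqref{eq:stop}.

For (b), put $z_j=e^{-U_j}|\xi_j|$. Since $\|A_{i,j}\|\le Ce^{U_j-U_i}$ for $i\le j$,
$$z_j\le Cz_0+Ce^{c_0D}\sum_{0\le i<j}e^{U_i}z_i^2,\qquad\text{while}\qquad\sum_{0\le i\le k}e^{U_i}\le e^{CD}/r.$$
If $c$ is large, induction gives $z_j\le2Cz_0$ for $0\le j\le k$. Thus $|\xi_j|\le\eta e^{(C-c)D}$. Times between returns cost one more factor $e^{CD}$. For negative times, use $f^{-1}$ and $V$.
\end{proof}

We have made no separation assumption on the images of cylinders. The next lemma takes its place.

\begin{lemma}\label{lem:overlap}
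A ball of radius $r$ meets $\pi(\cyl)$ for at most $\rho^2e^{CD}$ of the $r$-cylinders $\cyl$ with $D(\cyl)\le D$.
\end{lemma}

\begin{proof}
Let $\eta=e^{-cD}/3$, and cover the ball by $e^{CD}$ sets of diameter at most $\eta e^{-cD}r$. Fix one of these sets, and fix the values of $R_{-l}$ and $R_k$. By \eqref{eq:stop} there are at most $\rho^2e^{CD}$ choices in all. The remaining cylinders are determined by their words, which have a common duration $N$. Let $W$ be any finite set of these words. By Lemma~\ref{lem:geom}(b) there are points $z_w\in\pi[w]$, $w\in W$, whose orbits are pairwise $\eta$-close at times $0,\dots,N$.

Take $\Pi$ from Remark~\ref{rmk:concat}. By (S1), while a point of $\Pi(W^\Z)$ runs through a block $w$, it stays within $\eta$ of the orbit of $z_w$, except within $CD$ steps of the ends of the block. Choose a partition $\Q$ of $M$ so fine that points in one atom stay $3\eta$-close for this number of steps, both forwards and backwards. This can be done with $\#\Q\le e^{CD}$.

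Two points of $\Pi(W^\Z)$ with the same two-sided $\Q$-itinerary under $f^N$ are then $3\eta$-close at all times. By Lemma~\ref{lem:geom}(c) they are equal. So $\Q$ is a generator for $f^N$ on $\Pi(W^\Z)$, and Remark~\ref{rmk:concat} gives $\#W\le\#\Q$.
\end{proof}

\section{Proof of Theorem~\ref{thm:C}}\label{sec:local}

For $q\ge0$, a family of disjoint $r$-balls centred in the support, each of mass at least $r^{\alpha+\delta}$, has at most $Z_q(r)r^{-q(\alpha+\delta)}$ members. The usual covering argument therefore gives, when the sets are non-empty,
\begin{equation}\label{eq:general}
\dim_H\{\overline d_\mu\le\alpha\}\le\underline\tau(q)+q\alpha,\qquad
\dim_H\{\underline d_\mu\le\alpha\}\le\overline\tau(q)+q\alpha.
\end{equation}

The next lemma covers both cases of Section~\ref{sec:param}: exponential tails with $q$ near $1$, and a finite subalphabet with $q\in\R$ and $T=T_{S'}$.

\begin{lemma}\label{lem:typical}
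For $m_q$-almost every $\omega$,
$$\lim_{r\to0}\frac{\log\bar\mu(\cyl_r(\omega))}{\log r}=\alpha(q)\qquad\text{and}\qquad\overline d_\mu(\pi\omega)\le\alpha(q).$$
Every Borel set of positive $\pi_*m_q$-measure has Hausdorff dimension at least $T(q)+q\alpha(q)$.
\end{lemma}

\begin{proof}
The Gibbs properties and \eqref{eq:stop} give, for each $r$-cylinder in the alphabet considered,
\begin{equation}\label{eq:tilt}
m_q(\cyl)=\bar\mu(\cyl)^q\,r^{T(q)}\exp\Big(O(1)+O\big((|T^u(q)|+|T^s(q)|)D(\cyl)\big)\Big).
\end{equation}
Almost surely $R(\omega_i)=o(|i|)$, so $D(\cyl_r(\omega))=o(\rho)$. Apply Birkhoff's theorem to the future with $m_q^u$ and to the past with $m_q^s$. Sums over the past depend on the future only through a bounded error. With \eqref{eq:alpha} and \eqref{eq:stop}, this gives the stated limit. The bound on $\overline d_\mu$ follows from Lemma~\ref{lem:geom}(a), since $\pi_*\bar\mu\le C\mu$.

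Now let $\pi_*m_q(Y)>0$. By Egorov's theorem these limits are uniform on a set $\Sigma'\subset\pi^{-1}Y$ of positive measure. Lemma~\ref{lem:overlap} and \eqref{eq:tilt} give
$$m_q(\Sigma'\cap\pi^{-1}B(x,r))\le r^{T(q)+q\alpha(q)-o(1)}$$
uniformly in $x$. The mass distribution principle finishes the proof.
\end{proof}

Together with \eqref{eq:general}, this shows that for every scheme for $\mu$ and every finite $S'$,
\begin{equation}\label{eq:lowertau}
\underline\tau(q)\ge T_{S'}(q)\qquad(q\ge0).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
\textbf{The upper bound.} Up to a constant factor, $\mu$ is the sum of the \emph{pieces} $f^j_*\pi_*(\bar\mu|_\cyl)$. Here $\cyl$ is an $r$-cylinder and $0\le j<R|_\cyl$. Let $\mu_D$ be the sum of the pieces with $D(\cyl)=D$, so that $j<D$. Fix disjoint $r$-balls $B_i$. By Lemma~\ref{lem:geom}(a), a piece of $\mu_D$ charges at most $e^{CD}$ of them. The set $f^{-j}B_i$ is covered by $e^{CD}$ balls of radius $r$. So by Lemma~\ref{lem:overlap}, each $B_i$ is charged by at most $\rho^2e^{CD}$ pieces of $\mu_D$.

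Use H\"older's inequality with the first bound if $q\le1$, and with the second if $q\ge1$. This gives
$$\sum_i\mu_D(B_i)^q\le(\rho^2e^{CD})^{|q-1|}\,D\sum_{D(\cyl)=D}\bar\mu(\cyl)^q.$$
An $r$-cylinder only involves coordinates $|i|\le C\rho$. Hence those with $D(\cyl)=D$ have total $m_q$-measure $O(\rho e^{-\beta D})$. By \eqref{eq:tilt}, for $q$ near $1$,
$$\sum_i\mu_D(B_i)^q=O\big(\rho^3De^{(C|q-1|-\beta)D}r^{-T(q)}\big),$$
where $C$ does not depend on $q$. If $C|q-1|<\beta$ we can sum over $D$, using subadditivity for $q\le1$ and Minkowski's inequality for $q\ge1$. We obtain $\overline\tau(q)\le T(q)$. By \eqref{eq:lowertau}, $\tau(q)=T(q)$. By \eqref{eq:general}, $\DS_\mu(\alpha(q))\le T(q)+q\alpha(q)$.

\textbf{The lower bound.} For $\eta>0$, the set $\{\underline d_\mu\le\alpha(q)-\eta\}$ is empty or has dimension less than $T(q)+q\alpha(q)$, by \eqref{eq:general}. By Lemma~\ref{lem:typical} it is $\pi_*m_q$-null. Thus $d_\mu=\alpha(q)$ almost everywhere for $\pi_*m_q$, and the same lemma gives the lower bound.

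Finally, $m_1$ is equivalent to $\bar\mu$ and $d_\mu$ is $f$-invariant. So $d_\mu=\alpha(1)$ almost everywhere for $\mu$, and $\dim_H\mu=\alpha(1)$.
\end{proof}

We can now identify $\tau$ and decide when it is strictly convex.

\begin{proposition}\label{prop:convex}
In the settings of Theorems~\ref{thm:A} and~\ref{thm:B}, we have $\underline\tau\ge T_\phi$ on $[0,\infty)$. Near $1$, the function $\tau$ exists, is analytic and equals $T_\phi$. If $\alpha_{\min}<\alpha_{\max}$, then $\tau''(1)>0$.
\end{proposition}

\begin{proof}
The first claim follows from \eqref{eq:lowertau} and Proposition~\ref{prop:schemes}(a). For the scheme with exponential tails, $\tau=\sup_{S'}T_{S'}\le T_\phi$ near $1$. This gives the second.

Suppose that $\tau''(1)=0$. Then $\tau(q)=d(1-q)$ near $1$, for some $d$. Take a finite $\F\subset\M_+$ and its scheme from Proposition~\ref{prop:schemes}(a). Choose $d^u,d^s$ so that $G^u=\Phi+d^uU$ and $G^s=\Phi+d^sV$ have zero $\bar\mu$-mean. Testing the pressure against $\bar\mu$ gives
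$$P(\Phi+(q-1)G^*)\ge0\qquad\text{and}\qquad\sup_{S'}T^*_{S'}(q)\ge d^*(1-q).$$
The second inequality is strict whenever the first is. Applying \eqref{eq:lowertau} on both sides of $1$, we find that $d=d^u+d^s$ and that both pressures vanish near $q=1$. So $G^*$ has zero variance, and its Birkhoff sums are bounded. Hence, for all $q\in\R$,
$$T^*_{S'}(q)=T^*_{S'}(0)-qd^*\le1-qd^*.$$
Letting $q\to\pm\infty$ in Proposition~\ref{prop:schemes}(a), we get $\alpha^*=d^*$ on $\F$. As $\F$ was arbitrary, $\alpha_{\min}=\alpha_{\max}$.
\end{proof}

With Theorem~\ref{thm:C}, this proves Theorem~\ref{thm:A}(c) and Theorem~\ref{thm:B}(a).

\section{Bowen balls and the parameters $q\ge1$}\label{sec:large}

In this section and the next, $f$, $\phi$ and $\mu=\mu_\phi$ are as in Theorem~\ref{thm:A}. Unless we say otherwise, the scheme is that of Proposition~\ref{prop:schemes}(b).

\begin{lemma}\label{lem:gibbs}
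For every $\delta>0$ there are $\eps,C>0$ such that
$$\mu(B_n(x,\eps))\le Ce^{S_n\phi(x)+\delta n}\quad\text{for all }x\in\Lambda\text{ and }n\ge1.$$
\end{lemma}

\begin{proof}
We begin with a counting estimate. Let $W$ be a finite set of words of duration $N$. Suppose there are points $z_w\in\pi[w]$ whose orbits are pairwise $2\eps$-close for $N$ steps. We claim that $\#W\le Ce^{\delta N}$ if $\eps$ is small.

Let $X$ be the $f$-orbit of $\Pi(W^\Z)$. Its entropy is $(\log\#W)/N$. By (S1), two orbits starting in $\Pi(W^\Z)$ are $4\eps$-close except at $C_\eps$ times in each block. So the entropy of $X$ at scale $4\eps$ is at most $C'_\eps/N$. Bowen's inequality \cite{Bo} bounds the entropy by this quantity plus the tail entropy $h^*(4\eps)$. For $C^\infty$ maps, $h^*(\eps)\to0$ as $\eps\to0$, see \cite{Bu}. This proves the claim.

Now consider the points $(\omega,j)$ of the tower with $f^j\pi\omega\in B_n(x,\eps)$. Fix $A$ with $\beta A>\sup|\phi|$. Those for which the letter being read at time $0$ or at time $n$ has $R>An$ have $\hat\mu$-measure at most $Ce^{-\beta An}$, and can be ignored. For the others, let $w=\omega_0\dots\omega_{k-1}$ be the shortest word with duration $N>j+n$. Then $N\le(2A+1)n$.

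Fix $j$ and $N$, for which there are $O(n^2)$ choices. For each word that occurs, choose $z_w\in\pi[w]$ with $f^jz_w\in B_n(x,\eps)$. By (S4) and \eqref{eq:induced}, it remains to bound $\sum_we^{S_N\phi(z_w)}$.

Let $E_m$ be a maximal $(m,\eps)$-separated subset of $\Lambda$. Since the pressure is zero, $\sum_{y\in E_m}e^{S_m\phi(y)}\le Ce^{\delta m}$. Assign to $w$ points $y\in E_j$ and $y'\in E_{N-j-n}$ which shadow $z_w$ and $f^{j+n}z_w$. For small $\eps$,
$$S_N\phi(z_w)\le S_j\phi(y)+S_n\phi(x)+S_{N-j-n}\phi(y')+\delta N.$$
By the claim, each pair $(y,y')$ is assigned to at most $Ce^{\delta N}$ words. So the sum is at most $Ce^{S_n\phi(x)+3\delta N}$. Since $A$ does not depend on $\delta$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:lower}
For $\alpha\in(\alpha_{\min},\alpha_{\max})$ we have $\DS_\mu(\alpha)\ge L_\phi(\alpha)$.
\end{proposition}

\begin{proof}
Fix $\eta>0$. The function $T_\phi(q)+q\alpha$ is a supremum of affine functions, indexed by pairs of measures in $\M_+$. Slopes of both signs occur. By compactness, there are $Q>0$ and finitely many pairs for which the maximum exceeds $2$ at $\pm Q$ and exceeds $L_\phi(\alpha)-\eta$ on $[-Q,Q]$.

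Take the scheme given by Proposition~\ref{prop:schemes}(a) for these measures. By compactness again, some $T_{S'}(q)+q\alpha$ has the same two properties. Since $T_{S'}(0)\le2$, this function has an interior minimum $q$. There $-T'_{S'}(q)=\alpha$.

Let $\omega\in(S')^\Z$. Lemmas~\ref{lem:geom}(b) and~\ref{lem:gibbs}, with \eqref{eq:induced} and \eqref{eq:stop}, show that for each $\delta>0$,
$$\mu\big(B(\pi\omega,r/C)\big)\le Cr^{-\delta}\bar\mu(\cyl_r(\omega)).$$
By Lemma~\ref{lem:typical}, it follows that $d_\mu(\pi\omega)=\alpha$ for $m_q$-almost every $\omega$. The same lemma gives $\DS_\mu(\alpha)\ge T_{S'}(q)+q\alpha>L_\phi(\alpha)-\eta$.
\end{proof}

\begin{proposition}\label{prop:large}
For $1\le q<q_c$ we have $\overline\tau(q)\le T_\phi(q)$.
\end{proposition}

\begin{proof}
Put $t=-T^u_\phi(q)\ge0$. By \eqref{eq:pot}, \eqref{eq:T} and the definition of $q_c$,
$$h(\nu)+q\int\phi\,d\nu+t\lambda^u(\nu)\le0$$
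for every ergodic $\nu$ on $\Lambda$. Let $\psi_p=\frac1p\log\|Df^p\|$. The functions $h(\nu)+\int(q\phi+t\psi_p)\,d\nu$ are upper semicontinuous on the invariant measures. Along $p=2^i$ they decrease to a non-positive limit. So, given a small $\delta>0$, some $\psi=\psi_p$ satisfies $P((q\phi+t\psi)|_\Lambda)<\delta$. Also $\log\|Df^n\|\le S_n\psi+C_1$ for all $n$. Choose $\eps$ so that Lemma~\ref{lem:gibbs} holds at radius $3\eps$, and $\phi$ and $\psi$ vary by less than $\delta$ at distance $\eps$. Make the same choices for $f^{-1}$.

Take disjoint balls $B(x,r)$ centred in $\Lambda$. Let $n^+(x)$ be the first $n$ with
\begin{equation}\label{eq:nplus}
r\exp(S_n\psi(x)+\delta n+C_1)>\eps,
\end{equation}
and define $n^-(x)$ in the same way for $f^{-1}$. By induction and the mean value inequality, $f^jB(x,r)$ lies within $\eps$ of $f^jx$ for $-n^-<j<n^+$.

If $n^+$ or $n^-$ exceeds $A\rho$, Lemma~\ref{lem:gibbs} gives $\mu(B(x,r))\le Cr^{A|\sup_\Lambda\phi|/2}$. There are $O(r^{-2})$ balls, so these ones are negligible for a large $A$, independent of $\delta$.

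Group the other balls according to $n^+$, $n^-$ and points $y^+,y^-$ shadowing $x$. These points are taken from maximal $(n^\pm,\eps)$-separated subsets of $\Lambda$ for $f^{\pm1}$. The balls in a group lie in one two-sided Bowen ball of radius $3\eps$. Since $q\ge1$, Lemma~\ref{lem:gibbs} bounds the contribution of the group by
$$C\exp\Big(qS_{n^+}\phi(y^+)+q\sum_{0\le j<n^-}\phi(f^{-j}y^-)+O(\delta)\rho\Big).$$
By \eqref{eq:nplus} and the choice of $\psi$, summing over the points $y^+$ which occur gives
$$\sum e^{qS_{n^+}\phi(y^+)}\le Cr^{t-O(\delta)}\sum e^{S_{n^+}(q\phi+t\psi)(y^+)}\le Cr^{-T^u_\phi(q)-O(\delta)}.$$
The sum over $y^-$ is bounded in the same way, with $T_\phi^s$. There are $O(\rho^2)$ pairs $(n^+,n^-)$, so letting $\delta\to0$ proves the proposition.
\end{proof}

\section{Non-hyperbolic stretches carry at most half the entropy}\label{sec:small}

The aim of this section is the following estimate.

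\begin{proposition}\label{prop:small}
For $\frac12\le q\le1$ we have $\overline\tau(q)\le T_\phi(q)$.
\end{proposition}

Its proof needs two lemmas, and both rest on Yomdin's theory. Embed $M$ in a Euclidean space, and let $L\ge2$ bound $\|Df^{\pm1}\|$. Given $k\ge2$, a \emph{chart of size $\eps$} is a map $g:[0,1]^2\to M$ with $\|D^ig\|\le\eps$ for $1\le i\le k$. The following two facts hold with a constant $C_k$ which does not depend on $p$.
\begin{itemize}
\item[(Y1)] \emph{Reparametrisation} \cite{Yo87,Gr}. Let $p\ge1$, and let $\eps$ be small in terms of $k$ and $p$. Let $g$ be a chart of size $\eps$, and $B$ a ball of radius $\eps$. Then $(f^p\circ g)^{-1}B$ is covered by the images of at most $C_kL^{2p/k}$ maps $\gamma:[0,1]^2\to[0,1]^2$. They satisfy $\|D^i\gamma\|\le1$ for $1\le i\le k$, and each $f^p\circ g\circ\gamma$ is a chart of size $\eps$.
\item[(Y2)] \emph{Quantitative Sard theorem} \cite{Yo83}. If $g:[0,1]^2\to M$ has $\|D^kg\|\le H$, and $0<\eta\le H$, then $g(\{\|Dg\|\le\eta\})$ is covered by at most $C_k(H/\eta)^{2/k}$ balls of radius $\eta$.
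\end{itemize}
Given $\delta>0$, we choose $k$ large and then $p$ large, so that $2/k\le\delta$ and $2C_kL^{2p/k}\le e^{\delta p}$.

The first lemma says that if every tangent vector is expanded by $1/r$ at some time, then the itinerary nearly determines the position at scale $r$.

\begin{lemma}\label{lem:sard}
Let $\delta>0$ and let $\eps$ be small enough. For $a\le0\le b$ and $x\in M$, consider the points $y$ with $d(f^jx,f^jy)\le\eps$ for $a\le j\le b$ and
$$|\xi|\le r\max_{a\le j\le b}|Df^j\xi|\quad\text{for all }\xi\in T_yM.$$
They can be covered by $Ce^{\delta(b-a)}r^{-\delta}$ balls of radius $r$.
\end{lemma}

\begin{proof}
At the first multiple of $p$ in $[a,b]$, cover the relevant $\eps$-ball by boundedly many charts. Apply (Y1) at each later multiple. This takes $m\le(b-a)/p$ steps. Following the resulting charts back to time $0$, we cover our points by $Ce^{\delta(b-a)}$ maps $g:[0,1]^2\to M$ with
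$$\|D(f^j\circ g)\|\le L^p\eps\le1\quad(a\le j\le b).$$
Each $g$ is a chart composed with at most $m$ reparametrisations. So $\|D^kg\|\le C_k^m$, for a suitable choice of $C_k$. If $y=g(z)$ is one of our points, the hypothesis gives $\|Dg(z)\|\le r$. Now (Y2) gives the result with $2\delta$ in place of $\delta$.
\end{proof}

Let $y$ lie on the orbit of a point of $\pi(\Sigma)$. The splitting extends along this orbit. For $j\in\Z$ put
$$u_j=\log\|Df^j|_{E^u(y)}\|,\qquad v_j=\log\|Df^j|_{E^s(y)}\|.$$
We call the time $j$ \emph{good} if the angle between $E^u$ and $E^s$ at $f^jy$ is at least $1/\rho$, and
\begin{equation}\label{eq:good}
u_i\le u_j+\log\rho\ \text{ for all }i\le j,\qquad v_i\le v_j+\log\rho\ \text{ for all }i\ge j.
\end{equation}
By \eqref{eq:unif}, all returns to the base are good when $\rho$ is large. Let $\mathcal A_n$ be the set of $y$ for which $0$ is good and $u_j\le\rho$ for $0\le j\le n$. Let $\mathcal B_n$ be the set of $y$ for which $0$ and $n$ are consecutive good times.

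\begin{lemma}\label{lem:count}
Fix $A,\eps>0$ and $\frac12\le q\le1$. As $\rho\to\infty$, uniformly over $n\le A\rho$ and $(n+1,\eps)$-separated sets $E$,
$$\log\sum_{y\in E}e^{qS_n\phi(y)}\le
\begin{cases}T^u_\phi(q)\rho+o(\rho)&\text{if }E\subset\mathcal A_n,\\ o(\rho)&\text{if }E\subset\mathcal B_n.\end{cases}$$
The same holds for $f^{-1}$, with the stable and unstable directions exchanged.
\end{lemma}

\noindent\textbf{Note on the proof:} The idea of discarding the stretches on which a tangent vector does not grow, and building an invariant measure from the rest, is due to Buzzi, Crovisier and Sarig \cite{BCS2} and to Burguet \cite{Bur}. They work along curves. Our points need not lie on a common curve, so we use two-dimensional charts and (Y2). A threshold of half the entropy, for having long stable and unstable manifolds at once, also appears in the work of Burguet, Luo and Yang \cite{BLY}.

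\begin{proof}
Take a sequence $\rho\to\infty$ with corresponding $n$ and $E$. We pass to subsequences freely. Fix $\delta>0$, with $k$ and $p$ as above. Constants in $O(\delta)$ will not depend on $\delta$.

Call a multiple $j$ of $p$ in $[0,n]$ a \emph{record} if $u_j-\delta j\ge u_i-\delta i$ for all multiples $i$ of $p$ in $[0,j]$. There are at most $2^{n/p+1}$ possible sets of records. So, losing a factor $e^{O(\delta)\rho}$ in the sum, we may assume that all points of $E$ have the same records. We may also assume that $S_n\phi$ varies by at most $1$ on $E$.

\textbf{Step 1: only the records carry information.} Let $\eps'$ be small, and let $\Q$ be any finite partition with diameter less than $\eps'$. We claim that at most $e^{O(\delta)\rho}$ points of $E$ visit the same atoms of $\Q$ at all records.

We cover the images of such a set of points at times $0,p,2p,\dots$ by charts of size $\eps'$. Begin with $O(\rho^4)$ charts of size $\eps'/(C\rho^2)$. Time $0$ is good, and reparametrisations do not expand. So at each of our points, the $E^s$-component of the derivative of every later chart has norm at most $\eps'$.

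To pass from time $j-p$ to time $j$, first cut each chart into squares of side at most $e^{-\delta p}$ and rescale. Let $g$ be one of the resulting charts. If $j$ is a record, our points lie in a known ball of radius $\eps'$ at time $j$, and we apply (Y1).

Otherwise let $i<j$ be the last record. At time $i$, the $E^u$-component of the derivative was at most $2\eps'$. Since then it has been multiplied by at most $e^{u_j-u_i-\delta(j-i)}\le1$. Thus $\|D(f^p\circ g)\|\le3\eps'$ at our points. Also $\|D^k(f^p\circ g)\|\le2L^p\eps'$ when $\eps'$ is small. By (Y2), at time $j$ our points in this chart lie in $e^{O(\delta)p}$ balls of radius $\eps'$. We apply (Y1) to each ball.

Each step multiplies the number of charts by at most $e^{O(\delta)p}$. A final chart carries at most one point of $E$, because its images at times $0,\dots,n$ have diameter at most $CL^p\eps'<\eps$. This proves the claim.

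\textbf{Step 2: a limit measure.} For $\Delta\ge p$, let $I_\Delta$ be the union of the intervals $[i,j)$ over consecutive records with $j-i\le\Delta$. This set has at most $n/\Delta+1$ components, and misses at most $n/\Delta+1$ records. Moreover
\begin{equation}\label{eq:pliss}
u_j-u_{j-\ell}\ge\delta\ell-C_\Delta\qquad(j\in I_\Delta,\ 0\le\ell\le j).
\end{equation}

Let $\hat f$ be the map induced on the projective tangent bundle. For a line $\xi$ at $x$, let $\psi(x,\xi)=\log\|Df|_\xi\|$. Let $m$ be the uniform probability on $E$, lifted by $E^u$. By a diagonal argument, we may assume that
$$\nu_\Delta=\lim_{\rho\to\infty}\frac1\rho\sum_{j\in I_\Delta}\hat f^j_*m$$
exists for every integer $\Delta\ge p$. These measures increase to a measure $\nu$ of mass at most $A$. It is invariant, since $\|\hat f_*\nu_\Delta-\nu_\Delta\|\le2A/\Delta$. The inequalities \eqref{eq:pliss} pass to the limit. So the mean of $\psi$ is at least $\delta$ on almost every ergodic component of $\nu$.

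We extend entropy to finite measures by homogeneity, and write $h(\nu)$ for the entropy of the projection of $\nu$ to $\Lambda$. Choose $\Q$ in Step 1 with $\nu$-null boundary. That step gives
$$\log\#E\le H_m\Big(\bigvee_{j\in I_\Delta}f^{-j}\Q\Big)+(n/\Delta+1)\log\#\Q+O(\delta)\rho.$$
Apply Misiurewicz's block argument \cite{Mi} on each component of $I_\Delta$, and use the concavity of $H$. For each $\ell\ge1$ we get
$$\limsup\frac{\log\#E}\rho\le\frac1\ell H_{\nu_\Delta}\Big(\bigvee_{0\le j<\ell}f^{-j}\Q\Big)+\frac{4\ell A\log\#\Q}\Delta+O(\delta).$$
Letting $\Delta\to\infty$ and then $\ell\to\infty$ gives
\begin{equation}\label{eq:entropy}
\limsup\frac{\log\#E}\rho\le h(\nu)+O(\delta).
\end{equation}

\textbf{Step 3: the case $E\subset\mathcal A_n$.} The increments of $u$ between consecutive records are non-negative, and their sum is at most $\rho$. Hence $\int\psi\,d\nu\le1$. Since $\phi<0$ on $\Lambda$, we also have $\limsup S_n\phi/\rho\le\int\phi\,d\nu$ on $E$.

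Almost every ergodic component of $\nu$ satisfies $h+q\int\phi\le T^u_\phi(q)\int\psi$. If its entropy is positive, this holds by \eqref{eq:T}, since the positive exponent $\int\psi$ must be $\lambda^u$. If its entropy is zero, it holds because $\phi<0\le T_\phi^u(q)$. Integrating and using \eqref{eq:entropy},
$$\limsup\frac1\rho\log\sum_{y\in E}e^{qS_n\phi(y)}\le T^u_\phi(q)+O(\delta).$$

\textbf{Step 4: the case $E\subset\mathcal B_n$.} Here $n$ is also good. So the same construction can be run backwards from time $n$, using $f^{-1}$ and $E^s$. We fix the backward records at the outset as well, so that both constructions use the same set $E$. We obtain sets $J_\Delta\subset[0,n]$ and an invariant measure $\nu'$, which also satisfies \eqref{eq:entropy}. For $j\in J_\Delta$ and $0\le\ell\le n-j$ we have
\begin{equation}\label{eq:pliss2}
v_{j+\ell}-v_j\le-\delta\ell+C_\Delta.
\end{equation}

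We claim that $\#(I_\Delta\cap J_\Delta)=o(\rho)$ for each $\Delta$. Let $j$ lie in this intersection, at distance more than $C_\Delta/\delta$ from $0$ and $n$. Then $u_j\ge u_0$ and $v_j\ge v_n$. Since $0$ and $n$ are good, \eqref{eq:pliss} and \eqref{eq:pliss2} show that $j$ satisfies \eqref{eq:good} for large $\rho$. But $j$ is not good, so the angle between $E^u$ and $E^s$ at time $j$ is less than $1/\rho$.

If the claim failed, the measures $\frac1\rho\sum_{j\in I_\Delta\cap J_\Delta}\hat f^j_*m$ would have a non-zero limit. The lines $E^u$ and $E^s$ merge in this limit. So at almost every point, the backward averages of $\psi$ have lower limit at least $\delta$, and the forward averages have upper limit at most $-\delta$. However, this measure is dominated by an invariant one, namely a limit of $\frac1\rho\sum_{0\le j<n}\hat f^j_*m$. For an invariant measure the two averages agree almost everywhere. This contradiction proves the claim.

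Since $\phi<0$, the claim gives $\limsup S_n\phi/\rho\le\int\phi\,d(\nu+\nu')$ on $E$. Since the pressure is zero, $h(\nu)\le-\int\phi\,d\nu$, and likewise for $\nu'$. Averaging the two versions of \eqref{eq:entropy}, we obtain
$$\limsup\frac1\rho\log\sum_{y\in E}e^{qS_n\phi(y)}\le\Big(q-\frac12\Big)\int\phi\,d(\nu+\nu')+O(\delta)\le O(\delta).$$
As $\delta$ was arbitrary, the lemma is proved.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Let $y$ be the image of a point $(\omega,j)$ of the tower. Let $c^-\le0<c^+$ be consecutive good times of $y$. Let $j^+$ be the first time after $c^+$ with $u_{j^+}>u_{c^+}+\rho$, and let $b'<j^+\le b$ be consecutive good times. Define $a<a'\le c^-$ symmetrically, using $v$ and going backwards. This cuts $[a,b]$ into five segments. The three segments $[a,a']$, $[c^-,c^+]$ and $[b',b]$ are of type $\mathcal B$. The segment $[c^+,b']$ is of type $\mathcal A$, and $[a',c^-]$ is of type $\mathcal A$ for $f^{-1}$.

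By \eqref{eq:good}, both $u_b$ and $v_a$ are at least $\rho-2\log\rho$. The angles at times $a$ and $b$ are at least $1/\rho$. Splitting $\xi\in T_yM$ into its two components, we get
\begin{equation}\label{eq:expand}
|\xi|\le C\rho^3r\max(|Df^a\xi|,|Df^b\xi|).
\end{equation}

Returns to the base are good. So by (S2), $b-a\le C(\rho+D)$, where $D$ is the maximum of $R(\omega_i)$ over $|i|\le C\rho$. The tails are exponential. Hence, for a large $A$, we have $b-a\le A\rho$ outside a set of $\hat\mu$-measure at most $r^4$. Since $q\le1$, we may split $\mu$ into parts and add their contributions to $Z_q(r)$. The exceptional set contributes $O(r^{-2}r^{4q})=O(1)$, which is harmless since $T_\phi(q)\ge0$.

Fix $\delta>0$ and a small $\eps$. Group the remaining points according to their six times, and to five points which $\eps$-shadow the five segments. These points are taken from maximal separated subsets of the corresponding sets $\mathcal A$ and $\mathcal B$. A group lies in a Bowen ball of radius $2\eps$ over $[a,b]$. By Lemma~\ref{lem:gibbs}, its mass is at most $Ce^{\Theta+O(\delta)\rho}$, where $\Theta$ is the total of the Birkhoff sums of $\phi$ along the five shadowing segments. By \eqref{eq:expand} and Lemma~\ref{lem:sard}, it meets at most $Cr^{-O(\delta)}$ disjoint balls of radius $r$. So it contributes at most $Ce^{q\Theta+O(\delta)\rho}$ to $Z_q(r)$.

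For fixed times, the sum of $e^{q\Theta}$ is bounded by a product of five sums. By Lemma~\ref{lem:count}, this product is at most $\exp((T^u_\phi(q)+T^s_\phi(q))\rho+o(\rho))$. There are $O(\rho^6)$ choices of times, and $\delta$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Part (a) follows from Propositions~\ref{prop:convex}, \ref{prop:large} and~\ref{prop:small}. The inequality in (b) is Proposition~\ref{prop:lower}. If the infimum defining $L_\phi(\alpha)$ is attained at $q\in[\frac12,q_c)$, then (a) and \eqref{eq:general} give $\DS_\mu(\alpha)\le T_\phi(q)+q\alpha=L_\phi(\alpha)$. Part (c) was proved in Section~\ref{sec:local}.
\end{proof}

\section{H\'enon attractors}\label{sec:henon}

Part (a) of Theorem~\ref{thm:B} was proved in Section~\ref{sec:local}.

\begin{proof}[Proof of Theorem~\ref{thm:B}(b)]
Here $\alpha^s=\lambda^u/(\lambda^u+|\log b|)$. By Theorem~\ref{thm:C} and Proposition~\ref{prop:convex}, it is enough to show that $\lambda^u$ is not constant on $\M_+$.

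For $x\mapsto1-2x^2$, the fixed point $1/2$ and the orbit of period two lie in a transitive, locally maximal, expanding Cantor set. For $(a,b)$ near $(2,0)$ with $b>0$, this set continues to a horseshoe containing $z_*$. The horseshoe lies in $\Lambda=\overline{W^u(z_*)}$.

When $b=0$, the exponents of the two orbits are
$$\log\big(\sqrt{1+4a}-1\big)\qquad\text{and}\qquad\tfrac12\log(4a-4).$$
Their derivatives at $a=2$ are $1/3$ and $1/2$. So for each small $b$, the difference of the two unstable exponents is strictly monotone in $a$ near $2$, and vanishes at most once. On a horseshoe, every periodic measure is approximated, together with its exponents, by ergodic measures of positive entropy. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}(c)]
By \cite{BC}, the curve $W^u(z_*)$ contains a critical point $z$. Its unit tangent vector $\xi$ satisfies $|Df^n\xi|\le C\kappa^n$ for $n\ge0$, where $\kappa\to0$ as $b\to0$. Near the attractor, $\|Df\|\le6$.

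By \cite[Theorem 2]{BCS1}, $\mu$ is homoclinically related to the horseshoe above, and so to $z_*$. Its conditional measures on unstable manifolds have positive continuous densities \cite{LY}. By the inclination lemma, $\mu$ therefore dominates a non-zero integral of length measures on arcs which are graphs of bounded slope over $W^u_{loc}(z_*)$.

The stable eigenvalue at $z_*$ has modulus less than $b$. So the $j$th images of these arcs contain graphs within $Cb^j$ of $W^u_{loc}(z_*)$, and the density on them has dropped by a factor of at most $6^j$. A fixed further iterate carries them past $z$.

Put $\ell=\kappa^n$, and choose $j$ with $b^j$ comparable to $\ell^2$. Let $Y_n$ be the $C\ell^2$-neighbourhood of the arc of $W^u(z_*)$ of length $\ell$ centred at $z$. We have shown that
$$\mu(Y_n)\ge C^{-1}6^{-j}\ell\ge C^{-1}\ell^{1+2\log6/|\log b|}.$$
Points of $Y_n$ have the form $z+t\xi+O(\ell^2)$ with $|t|\le\ell$. Near them, $\|D^2f^n\|\le C6^{2n}$. By Taylor's formula,
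$$f^nY_n\subset B(f^nz,r_n),\qquad\text{where }r_n=C(6\kappa)^{2n}.$$
Since $\mu$ is invariant, $\mu(B(f^nz,r_n))\ge C^{-1}r_n^{\gamma(b)}$, with
$$\gamma(b)=\frac{(1+2\log6/|\log b|)\,|\log\kappa|}{2(|\log\kappa|-\log6)}\longrightarrow\frac12\quad\text{as }b\to0.$$
The sequence $r_n$ is geometric, so $\underline\tau(q)\ge-q\gamma(b)$ for $q\ge0$. On the other hand, Ruelle's inequality gives $T_\phi(q)\le1-q$ for $q\ge1$. Hence $\underline\tau(q)>T_\phi(q)$ whenever $q>1/(1-\gamma(b))$, and this threshold tends to $2$.
\end{proof}

\end{document}
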